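\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unbounded orbits for the cubic Schr\"odinger equation]{Growth of Sobolev norms for the defocusing cubic Schr\"odinger equation: unbounded orbits on the torus with a convolution potential}
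\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on $\T^d$, $d\geq2$, with a real, time independent convolution potential. For every $1<s<2$ we construct an arbitrarily small H\"older potential, and a solution with arbitrarily small $H^s$ data, whose $H^r$ norm is comparable to $t^{r-1}$ for all large $t$ and all $1<r\leq s$. This answers Bourgain's question on unbounded orbits within the class of equations with convolution potentials. The exponent $r-1$ is the one in the upper bounds known on $\T^2$ without potential. Up to a phase, the solution converges uniformly to a constant, while a fixed amount of its energy escapes to infinite frequency through an infinite chain of three-wave resonances.
\end{abstract}

\maketitle

\section{Introduction}

Consider the defocusing cubic Schr\"odinger equation on $\T^d=(\mathbb R/2\pi\Z)^d$,
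\begin{equation}\label{NLS}
 i\partial_tu+\Delta u-V*u=|u|^2u,\qquad u|_{t=0}=u_0,
\end{equation}
where $V$ is real and even. The measure on $\T^d$ has total mass one, so that $V*$ multiplies the $k$-th Fourier coefficient by $\widehat V(k)$. Conservation of mass and energy keeps the $H^1$ norm bounded. Stronger norms are controlled by no known conservation law. Their growth measures the transfer of energy to small scales.

Upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{S}; see also \cite{CW}. For $V=0$ on $\T^2$, Planchon, Tzvetkov and Visciglia \cite{PTV} proved that
\begin{equation}\label{upper}
 \|u(t)\|_{H^r}\leq C_\eps(1+|t|)^{r-1+\eps},\qquad r=2,3,\dots,
\end{equation}
and they obtained an exponential bound on closed three-dimensional manifolds. Ivanovici and Planchon \cite{IP} recently extended the exponential bound to three-dimensional manifolds with strictly convex boundary. These results leave open whether any solution actually has an unbounded orbit. On tori this question was raised by Bourgain \cite{B00}.

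The known lower bounds are of two kinds. The first is large but finite growth. After the work of Kuksin \cite{K}, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed solutions on $\T^2$ whose $H^r$ norm is multiplied by any prescribed factor. Guardia and Kaloshin \cite{GK} estimated the time this takes. Guardia \cite{G} extended their result to equation \eqref{NLS}, which is the standard model in KAM and normal form theory \cite{BG,EK}. These solutions are not controlled after that time. The second kind is unbounded growth in a different setting: for specially designed nonlocal nonlinearities \cite{B96,H}, on the noncompact manifolds $\mathbb R\times\T^d$ \cite{HPTV}, for the harmonic oscillator with a time dependent potential \cite{Ch}, and for the cubic Szeg\H o equation \cite{GG}. To our knowledge, no unbounded orbit has been obtained for an autonomous Schr\"odinger equation on a compact manifold with the defocusing nonlinearity $|u|^2u$. Our main result provides one, and determines its rate of growth.

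\begin{thm}\label{main}
Let $d\geq2$, $1<s<2$ and $\eps>0$. There exist $\alpha>0$, a real even potential $V$ with $\|V\|_{C^\alpha(\T^d)}\leq\eps$ and $\widehat V\geq0$, and a solution $u\in C([0,\infty);H^s(\T^d))$ to \eqref{NLS} with $\|u_0\|_{H^s}\leq\eps$, such that for every $1<r\leq s$,
\begin{equation}\label{growth}
 c\,(1+t)^{r-1}\leq\|u(t)\|_{H^r(\T^d)}\leq C\,(1+t)^{r-1},\qquad t\geq0,
\end{equation}
with constants $0<c<C$ independent of $t$.
\end{thm}

The solutions are perturbations of a constant, and we can describe their behavior at infinity.

\begin{thm}\label{main2}
Let $V$ be the potential constructed for Theorem \ref{main}, and let $m=\widehat V(0)>0$. Every $H^s$ neighborhood of the constant $\sqrt m$ contains the datum of a solution which satisfies \eqref{growth} and, for some real function $\theta$,
\begin{equation}\label{asympt}
 \lim_{t\to\infty}\|u(t)-\sqrt m\,e^{i\theta(t)}\|_{L^\infty}=0,\qquad
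 \liminf_{t\to\infty}\|\nabla u(t)\|_{L^2}>0.
\end{equation}
In particular its orbit is not relatively compact in the energy space.
\end{thm}

\begin{rmq}
The potential is explicit, see \eqref{defV}. It has only $O(\log^2R)$ nonzero Fourier coefficients in the ball of radius $R$. It is tuned, and the proof needs it: we do not settle the case $V=0$. Nor do we obtain smooth potentials, or data in $H^2$.
\end{rmq}

\begin{rmq}
The exponent in \eqref{growth} is that of \eqref{upper}. Our potential is a small self-adjoint perturbation of negative order which commutes with translations. Hence, for $1<r<2$, a proof of a bound $o(t^{r-1})$ for $V=0$ would have to use a property of the Laplacian which such perturbations destroy.
\end{rmq}

\begin{rmq}
Both $V$ and $u$ depend on two variables only and are even in each of them. The same growth therefore occurs in the convex domain $(0,\pi)^d$ with Neumann boundary condition, where $V*$ is diagonal in the basis of cosines.
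\end{rmq}

Let us describe the mechanism. Near a constant solution the nonlinearity is quadratic at leading order, and two waves with orthogonal frequencies $p,q$ are close to resonance with the wave $p+q$. Identify $\Z^2$ with $\Z[i]$. The four frequencies of modulus $2^{n/2}$ then feed the four frequencies of modulus $2^{(n+1)/2}$. These frequencies were used for a finite time cascade by Carles and Faou \cite{CF}. The potential makes this chain exactly resonant, and it slightly detunes the interactions between different generations. The amplitudes along the chain then obey, at leading order,
\begin{equation}\label{toy}
 \dot x_n=x_{n-1}^2-2\,\overline{x_n}\,x_{n+1}.
\end{equation}
For real amplitudes this is a dyadic model of turbulence \cite{DN,KP,KZ}. It is usually studied with coefficients that increase with $n$; in that case the energy of positive solutions decays like $t^{-2}$ \cite{BFM}. Here the energy $\sum2^nx_n^2$ is conserved and travels at frequency $t$. It leaves behind amplitudes of size $O(1/t)$, so the perturbation tends to zero and the higher order terms become negligible.

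The difficulty is that positive solutions of \eqref{toy} are unstable under complex perturbations. We solve for the real parts of the amplitudes forward in time, without comparing them to any reference solution. We solve for their imaginary parts, and for all other Fourier modes, backward from $t=+\infty$. Positivity of the real parts makes the backward problem almost contractive. The main step is to show that positivity survives error terms of arbitrary sign.

The paper is organized as follows.
\begin{itemize}[leftmargin=5.5mm]
\item In Section \ref{secred} we define the potential and reduce \eqref{NLS} to a resonant system with a remainder.
\item Section \ref{secdyadic} deals with the forced dyadic model: positivity, decay, and speed of the cascade.
\item In Section \ref{secproof} we solve the backward problem and prove both theorems by a fixed point argument.
\end{itemize}

We write $A\lesssim B$ for $A\leq CB$, and $A\sim B$ if also $B\lesssim A$. Until Section \ref{secend}, such constants may depend on the parameters $m$ and $\delta$ introduced below, but not on the time or on the initial time $t_0$. An \emph{absolute} constant depends on no parameter. We identify functions with their sequences of Fourier coefficients.

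\section{Reduction to a resonant system}\label{secred}

It is enough to treat $d=2$, since functions of two variables may be viewed as functions on $\T^d$.

\subsection{Choice of the potential}

Two absolute constants $\eps_1,m_0\in(0,1/10)$ will be fixed in Section \ref{secdyadic}. Let
\begin{equation}\label{param}
 0<\delta\leq\min\Big(\frac1{100},\frac{\eps_1}2\Big),\qquad s=\frac{2-2\delta}{1+\delta},\qquad \sigma=\frac\delta{10},\qquad 0<m\leq m_0.
\end{equation}
As $s\to2$ when $\delta\to0$, it suffices to prove the theorems for these values of $s$.

For $n\geq0$ set
\[
 k_n=(1+i)^n,\qquad \lambda_n=|k_n|=2^{n/2},\qquad \Cc_n=\{\pm k_n,\pm ik_n\},\qquad \Cc=\bigcup_{n\geq0}\Cc_n.
\]
The \emph{generation} $\Cc_n$ consists of all Gaussian integers of norm $2^n$. A \emph{triad} is an ordered pair $(p,q)$ of nonzero orthogonal vectors of $\Z^2$. Its \emph{legs} are $p$ and $q$, and its \emph{hypotenuse} is $p+q$.

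\begin{lemma}\label{thales}
The hypotenuse of a triad belongs to $\Cc_n$ if and only if $n\geq1$ and both legs belong to $\Cc_{n-1}$.
\end{lemma}

\begin{proof}
If $k=p+q\in\Cc_n$, then $|p-q|=|k|$, so $p-q\in\{\pm k,\pm ik\}$. The legs are nonzero, hence $p-q=\pm ik$ and $|p|^2=|q|^2=2^{n-1}$. The converse is Pythagoras' theorem.
\end{proof}

A triad is \emph{mixed} if its legs belong to two different generations. Let $\Mc$ be the set of hypotenuses of mixed triads. It is disjoint from $\Cc$ by Lemma \ref{thales}. Put $\Omega_k=|k|^2$ on $\Cc$ and $\Omega_k=|k|^2+m|k|^{-\sigma}$ on $\Mc$, and define
\begin{equation}\label{defV}
 \widehat V(0)=m,\qquad
 \widehat V(k)=\sqrt{\Omega_k^2+m^2}-|k|^2\quad(k\in\Cc\cup\Mc),\qquad
 \widehat V(k)=0\quad\text{otherwise}.
\end{equation}
We have $0\leq\widehat V(k)\leq2m|k|^{-\sigma}$ for $k\neq0$, and $\Cc\cup\Mc$ has $O(j^2)$ points of modulus at most $2^j$. Thus $V$ is real and even, and $\|V\|_{C^{\sigma/2}}\leq C_\delta m$. We extend the definition of $\Omega_k$ to all $k\neq0$ by
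\[
 \Omega_k=\big((|k|^2+\widehat V(k))^2-m^2\big)^{1/2}=|k|^2+d_k.
\]
Then
\begin{equation}\label{dk}
 |d_k|\leq m,\qquad d_k=0\ \text{ on }\Cc,\qquad d_k=m|k|^{-\sigma}\ \text{ on }\Mc.
\end{equation}

From now on, all sequences $x=(x_k)_{k\in\Z^2}$ satisfy $x_0=0$ and are invariant under $k\mapsto ik$ and $k\mapsto\bar k$. Every operation below preserves this class. Such a sequence is even, and it is constant on each generation. We write $|x|=(|x_k|)_k$, and $|x|^{*j}$ for its $j$-th convolution power. Inequalities between sequences are meant coefficientwise.

\subsection{Removal of the zero mode and diagonalization}

The reduction in this subsection is that of Faou, Gauckler and Lubich \cite{FGL}. Let $\langle\cdot\rangle$ denote the mean over $\T^2$. For $w$ of mean zero with $\|w\|_{L^2}^2<m$, set
\[
 \rho=(m-\|w\|_{L^2}^2)^{1/2},\qquad U=\rho+w,\qquad \Lambda=\rho^{-1}\Re\langle|U|^2U\rangle.
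\]
Suppose that $w\in C([t_0,\infty);H^s)$ solves
\begin{equation}\label{eqw}
 i\partial_tw=-\Delta w+V*w-(m+\Lambda)w+|U|^2U-\langle|U|^2U\rangle.
\end{equation}
Then $\partial_t\|w\|_{L^2}^2=2\Im\langle\bar w|U|^2U\rangle=-2\rho\Im\langle|U|^2U\rangle$, that is, $i\dot\rho=\langle|U|^2U\rangle-\Lambda\rho$. Adding this to \eqref{eqw} and using $V*\rho=m\rho$, we see that
\begin{equation}\label{defu}
 u=\exp\Big(-i\int_{t_0}^t(m+\Lambda)\,dt'\Big)(\rho+w)
\end{equation}
solves \eqref{NLS}.

We now expand \eqref{eqw} in powers of $w$. Both $\rho-\sqrt m$ and $\Lambda-m$ are at least quadratic in $w$. Therefore, for $k\neq0$,
\begin{equation}\label{eqwk}
 i\dot w_k=(|k|^2+\widehat V(k))w_k+m\,\overline{w_{-k}}+\frac{\partial H_3}{\partial\overline{w_k}}+R(w)_k,
 \qquad H_3=\sqrt m\,\langle|w|^2(w+\bar w)\rangle.
\end{equation}
The remainder $R$ is a power series whose terms are products of $w$, $\bar w$ and means of such products. It converges for $w$ small in $\ell^1$, and $|R(w)|\leq\sum_{j\geq3}C^j|w|^{*j}$. To bound the means we use $(|w|^{*j})_0\,g\leq|w|^{*j}*g$ for $g\geq0$.

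Define $c_k>s_k>0$ by $c_k^2-s_k^2=1$ and $s_k/c_k=m/(|k|^2+\widehat V(k)+\Omega_k)$. The Bogoliubov transformation
\[
 w_k=c_ka_k-s_k\overline{a_{-k}}
\]
is symplectic, and it is an isomorphism of $\ell^1$ and of each $H^r$. It turns the linear part of \eqref{eqwk} into $i\dot a_k=\Omega_ka_k$. In the new variables,
\[
 H_3=2\sqrt m\,\Re\sum_{p,q}\big(\gamma_{p,q}\,a_pa_q\overline{a_{p+q}}+\gamma'_{p,q}\,a_pa_qa_{-p-q}\big).
\]
The coefficients are real, symmetric in $(p,q)$ and invariant under the symmetries of the lattice. Since $c_k=1+O(m)$ and $s_k=O(m)$, we have $\gamma_{p,q}=1+O(m)$ and $\gamma'_{p,q}=O(m)$, with absolute constants.

Finally we set
\[
 a_k=\frac i{2\sqrt m}\,e^{-i|k|^2t}\,\xi_k.
\]
With $(D\xi)_k=d_k\xi_k$, equation \eqref{eqwk} becomes
\begin{equation}\label{eqxi}
 \dot\xi=-iD\xi+\Nc_t(\xi,\xi)+\Rc_t(\xi),\qquad |\Rc_t(\xi)|\leq\sum_{j\geq3}C^j|\xi|^{*j}.
\end{equation}
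Here $\Nc_t$ is symmetric and $\mathbb R$-bilinear. Writing $\xi^+=\xi$ and $\xi^-=\bar\xi$, its $k$-th component is a sum of monomials
\begin{equation}\label{monomial}
 c\,e^{i\Phi t}\,\xi_p^{\iota}\xi_q^{\iota'},\qquad \iota,\iota'\in\{+,-\},\qquad k=\iota p+\iota'q,\qquad \Phi=|k|^2-\iota|p|^2-\iota'|q|^2,
\end{equation}
with uniformly bounded coefficients $c$. The monomials with $\Phi=0$ are exactly those attached to triads, and their sum is
\begin{equation}\label{respart}
 \frac12\sum_{p+q=k,\ p\perp q}\gamma_{p,q}\,\xi_p\xi_q-\sum_{q\perp k}\gamma_{k,q}\,\overline{\xi_q}\,\xi_{k+q}.
\end{equation}

\subsection{A normal form}

We remove the monomials with $\Phi\neq0$, and those attached to mixed triads. For the latter the divisor tends to zero at high frequency, so we only remove them up to frequency $t^3$. Let $\chi$ be smooth with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\pi_t(p,q)=\chi(|p+q|/t^3)$ for a mixed triad, and $\pi_t(p,q)=1$ for any other triad. Define the symmetric $\mathbb R$-bilinear map $\Qc_t$ by
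\begin{equation}\label{defQ}
 \Qc_t(x,x)_k=\frac12\sum_{p+q=k,\ p\perp q}\pi_t(p,q)\gamma_{p,q}\,x_px_q-\sum_{q\perp k}\pi_t(k,q)\gamma_{k,q}\,\overline{x_q}\,x_{k+q}.
\end{equation}

\begin{prop}\label{propNF}
For $t\geq1$ there are a symmetric bilinear map $\Bc_t$ and a map $\Ec_t$, defined and continuous on the ball of $\ell^1$ of radius $c\,t^{-3\sigma}$ for some $c>0$, such that
\begin{equation}\label{majorant}
 |\Bc_t(x,y)|\lesssim t^{3\sigma}|x|*|y|,\qquad
 |\Ec_t(x)|\leq\sum_{j\geq3}(Ct^{3\sigma})^j|x|^{*j}+\frac1t\sum_{j\geq2}(Ct^{3\sigma})^j|x|^{*j},
\end{equation}
and with the following property. If $x(t)$ stays in that ball and solves
\begin{equation}\label{eqx}
 \dot x=-iDx+\Qc_t(x,x)+\Ec_t(x),
\end{equation}
then $\xi=x+\Bc_t(x,x)$ solves \eqref{eqxi}.
\end{prop}

\begin{proof}
To each monomial \eqref{monomial} attach the weight $\pi_t$ of its triad if $\Phi=0$, and the weight $\pi_t=0$ if $\Phi\neq0$. Let
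\[
 \Theta=\Omega_k-\iota\Omega_p-\iota'\Omega_q=\Phi+d_k-\iota d_p-\iota'd_q.
\]
If $\Phi\neq0$, then $|\Theta|\geq1/2$ by \eqref{dk}. If $\Phi=0$ and $\pi_t\neq1$, the triad is mixed and its hypotenuse $h$ satisfies $|h|\leq2t^3$. In that case $|\Theta|=d_h\gtrsim t^{-3\sigma}$.

Define $\Bc_t$ by multiplying each monomial of $\Nc_t$ with $\pi_t\neq1$ by $(1-\pi_t)/(i\Theta)$, and discarding the others. Define $\widetilde\Bc_t$ in the same way with the factor $-\partial_t\pi_t/(i\Theta)$. Then the first bound in \eqref{majorant} holds, and $|\widetilde\Bc_t(x,x)|\lesssim t^{3\sigma-1}|x|^{*2}$.

If $\dot x=-iDx+Z$ and $\xi=x+\Bc_t(x,x)$, differentiating each monomial gives
\[
 \dot\xi+iD\xi=Z+2\Bc_t(x,Z)+\widetilde\Bc_t(x,x)+\Nc_t(x,x)-\Qc_t(x,x).
\]
Hence \eqref{eqxi} holds when $Z=\Qc_t(x,x)+\Ec_t(x)$, where
\[
 \Ec_t(x)=\big(\mathrm{Id}+2\Bc_t(x,\cdot)\big)^{-1}
 \Big[\Nc_t(\xi,\xi)-\Nc_t(x,x)+\Rc_t(\xi)-2\Bc_t\big(x,\Qc_t(x,x)\big)-\widetilde\Bc_t(x,x)\Big].
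\]
The inverse is given by its Neumann series. All terms in the bracket are at least cubic, except the last one, which carries a factor $1/t$. This proves the second bound in \eqref{majorant}.
\end{proof}

\section{Estimates for the dyadic model}\label{secdyadic}

\subsection{The forced system}

We work on $[t_0,\infty)$, where $t_0$ is large depending on $m$ and $\delta$. Set
\[
 K=K(t)=t^{1+\delta},\qquad \omega_t(k)=(1+|k|/K)^s,\qquad W_t(k)=(K+|k|)^s,\qquad \|f\|_t=\|\omega_tf\|_{\ell^2}.
\]
By \eqref{param}, $K^s=t^{2-2\delta}$ and $W_t=t^{2-2\delta}\omega_t$. Let $\Fc$ be the set of measurable functions $t\mapsto f(t)$, with values in our class of sequences, such that
\begin{equation}\label{defF}
 \|f(t)\|_t\leq t^{-3+\delta},\qquad\text{or equivalently}\qquad\|W_tf(t)\|_{\ell^2}\leq t^{-1-\delta}.
\end{equation}

Generation $n$ is \emph{active} at time $t$ if $t\geq T_n:=\max(t_0,\lambda_n^{1/2})$, that is, if $\lambda_n\leq t^2$. Let $N(t)$ be the last active generation. Put
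\[
 g_n=\gamma_{k_n,ik_n}=1+O(m),\qquad \nu_n=\frac{T_n^{-\delta/2}}{W_{T_n}(k_n)}.
\]
We take $m_0$ so small that $1/2\leq g_n\leq2$. Given $f\in\Fc$, set $f_n=\Re f_{k_n}$. Define real functions $X_n$ by $X_{-1}=0$, $X_n(t)=0$ for $t<T_n$, and
\begin{equation}\label{eqX}
 \dot X_n=g_{n-1}X_{n-1}^2-2g_nX_nX_{n+1}+f_n\quad(t>T_n),\qquad X_n(T_n)=\nu_n.
\end{equation}
On every bounded time interval this is a finite system of ordinary differential equations. The small positive values $\nu_n$ are there to dominate the forcing.

\begin{prop}\label{propX}
There is an absolute constant $b$ such that the following holds for $t_0$ large. For every $f\in\Fc$, the solution of \eqref{eqX} is global, and for all $t\geq t_0$, $n\geq0$ and $j\geq0$,
\begin{gather}
 c\,t_0^{-2+5\delta}\leq\sum_n\lambda_n^2X_n(t)^2\leq1,\label{Xenergy}\\
 0\leq X_n(t)\leq b/t,\label{Xsup}\\
 X_n(t)\leq C_j\big(t^{-1}(t/\lambda_n)^{2^j}+\lambda_n^{-s}\big).\label{Xfront}
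\end{gather}
\end{prop}

Taking $j$ large in terms of $\delta$ in \eqref{Xfront}, we get
\begin{equation}\label{Xtail}
 X_n(t)\lesssim\lambda_n^{-s}\qquad\text{if }\lambda_n\geq K(t).
\end{equation}

\subsection{An averaging lemma}

The forcing has size $t^{-3+\delta}$. It can therefore change the sign of $X_n$ if this amplitude decays like $t^{-2}$. The decay of $X_n$ is caused by $X_{n+1}$, at the rate $2X_{n+1}$. The exact solution $X_n=1/t$ of the bi-infinite model shows that this rate may well be $2/t$. The next lemma says that it is strictly smaller on average when $X_n$ is too small to feed $X_{n+1}$.

\begin{lemma}\label{lemavg}
For every $b\geq1$ there exist $\eps_1\in(0,1/10)$ and $L\geq1$ with the following property. Let $Y_n:[0,L]\to[0,b]$, $n\geq0$, and $Y_{-1}=0$. Assume that each $Y_n$ is absolutely continuous except for at most one jump, of size at most $\eps_1$, and that
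\[
 \big|Y_n'-(Y_n+Y_{n-1}^2-2Y_nY_{n+1})\big|\leq\eps_1\quad\text{a.e.}
\]
Then $\int_0^LY_0\,d\tau\leq(1-\eps_1)L$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\eps_1=1/j$ and $L=j$ for all large $j$. Push forward the normalized Lebesgue measure of $[0,j]$ by $(Y_n)_{n\geq0}$, and extract a weak limit. We obtain a probability measure on the compact space $[0,b]^{\N}$. We denote its expectation by $\mathbb E$ and the coordinates by $Y_n$. It satisfies $\mathbb E\,Y_0\geq1$. For every polynomial $\varphi$ in finitely many coordinates, the chain rule gives
\[
 \mathbb E\,\Lc\varphi=0,\qquad \Lc=\sum_{n\geq0}(Y_n+Y_{n-1}^2-2Y_nY_{n+1})\,\partial_{Y_n}.
\]

Let $\vartheta=1-\eta$ with $\eta>0$ small, and let $a=\vartheta^{-2}$. Shifting indices and completing a square, we find
\begin{align*}
 \sum_{n\geq0}\vartheta^n\Lc\big(aY_n-\tfrac12Y_n^2\big)
 &=\sum_{n\geq0}\vartheta^n\Big[aY_n+(a\vartheta-1)Y_n^2+Y_{n+1}\big((2-\vartheta)Y_n^2-2aY_n\big)\Big]\\
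 &=aY_0+AY_0^2+\sum_{n\geq1}\vartheta^n(AY_n^2-BY_n)
 +(2-\vartheta)\sum_{n\geq0}\vartheta^nY_{n+1}\Big(Y_n-\frac a{2-\vartheta}\Big)^2,
\end{align*}
where
\[
 A=a\vartheta-1=\eta+O(\eta^2),\qquad B=\frac{a^2}{\vartheta(2-\vartheta)}-a=2\eta+O(\eta^2).
\]
All these series converge uniformly. Since $AY^2-BY\geq-B^2/(4A)=-\eta+O(\eta^2)$, the sum over $n\geq1$ is at least $-1-O(\eta)$. We take expectations, keep two terms of the last sum and let $\eta\to0$:
\[
 \mathbb E\big[Y_0+Y_1(Y_0-1)^2+Y_2(Y_1-1)^2\big]\leq1.
\]
It follows that $\mathbb E\,Y_0=1$, and that $Y_1(Y_0-1)=Y_2(Y_1-1)=0$ almost surely.

Testing with $\varphi=Y_0^2$ and with $\varphi=Y_0$ gives
\[
 \mathbb E\,Y_0^2=2\,\mathbb E\,Y_0^2Y_1=2\,\mathbb E\,Y_0Y_1=\mathbb E\,Y_0=1.
\]
Thus $Y_0=1$ almost surely. Next, $\varphi=(Y_0-1)(1-2Y_1)$ gives $\mathbb E(1-2Y_1)^2=0$. So $Y_1=1/2$, and consequently $Y_2=0$. But then $\mathbb E\,\Lc Y_1=3/2$, a contradiction.
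\end{proof}

\subsection{Proof of Proposition \ref{propX}}

Below, $o(1)$ denotes a quantity which tends to zero as $t_0\to\infty$, uniformly in $t$, $n$ and $f$. The basic identity, valid between activation times for $N\leq N(t)$, is
\begin{equation}\label{flux}
 \frac d{dt}\sum_{n\leq N}2^nX_n^2=-2^{N+2}g_NX_N^2X_{N+1}+2\sum_{n\leq N}2^nX_nf_n.
\end{equation}

\subsubsection{The energy}
Let $E=\sum_n\lambda_n^2X_n^2$. For $N=N(t)$ the first term on the right of \eqref{flux} vanishes. By \eqref{defF}, the forcing changes $E^{1/2}$ by at most
\[
 \int_{t_0}^\infty K^{1-s}t^{-1-\delta}\,dt\lesssim t_0^{-1+2\delta}.
\]
Activations increase $E$, and $\sum_n\lambda_n^2\nu_n^2=o(1)$. Choosing $n$ with $\lambda_n\sim K(t_0)$ shows that
\[
 E(t_0)^{1/2}\gtrsim K(t_0)^{1-s}t_0^{-\delta/2}=t_0^{-1+5\delta/2}.
\]
This proves \eqref{Xenergy} and global existence.

Let $t_*\in(t_0,\infty]$ be the first time at which an active amplitude vanishes. We prove the upper bounds for $t\leq t_*$, and then show that $t_*=\infty$.

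\subsubsection{Decay}
Set
\[
 e_N=\Big(\sum_{n\leq N}2^{n-N}X_n^2\Big)^{1/2},\qquad e=\sup_Ne_N.
\]
Then $X_n\leq e$ and $e_N\leq1/\lambda_N$. By \eqref{flux} and positivity, after a time $t_1$ the quantity $e_N$ can only increase through the forcing and the activations. The total increase is $O(t_1^{-3/2})$.

We claim that there is an absolute $c\in(0,1/4)$ such that
\begin{equation}\label{claim}
 A\geq1/t_1\ \text{ and }\ e(t_1)\leq A\quad\Longrightarrow\quad e(t_1+1/A)\leq(1-c)A,
\end{equation}
provided $t_1+1/A\leq t_*$. On $J=[t_1,t_1+1/A]$ all amplitudes are at most $2A$. For active $n$ we therefore have
\begin{equation}\label{lowerode}
 \dot X_n\geq\tfrac12X_{n-1}^2-8AX_n-o(1)A^2.
\end{equation}
Fix $N$ with $e_N(t_1+1/A)>3A/4$. Then $e_N(t_1)\geq0.7A$, so $\lambda_N\leq2t_1$, and generation $N+1$ is active on $J$. Since
\[
 e_N^2=X_N^2+\tfrac12X_{N-1}^2+\tfrac14e_{N-2}^2
\]
(terms with negative indices being zero), one of $X_{N-1}(t_1)$ and $X_N(t_1)$ is at least $0.4A$. Starting from that one, apply \eqref{lowerode} successively up to $n=N+1$. We obtain $X_N,X_{N+1}\geq c_1A$ on the last third of $J$, with an absolute $c_1>0$. Now \eqref{flux} yields
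\[
 e_N(t_1+1/A)^2\leq\big(1-\tfrac23c_1^3+o(1)\big)A^2,
\]
which proves \eqref{claim}.

We have $e(t_0)\leq1/t_0$. Apply \eqref{claim} at the times $\tau_j=(1+c)^jt_0$, with $A=1/(c\tau_j)$. By induction $e(\tau_j)\leq1/(c\tau_j)$. Hence $e(t)\leq b/t$ with $b=4/c$, which is the upper bound in \eqref{Xsup}.

We now fix $\eps_1$ and $L$ by applying Lemma \ref{lemavg} with this $b$. We then choose $m_0$ so small that $|g_n-1|\leq\eps_1/(12b^2)$ for all $n$. These constants are absolute, as announced before \eqref{param}.

\subsubsection{The speed of the cascade}
Fix $t$ and let $M_n=\sup_{[t_0,t]}X_n$. By \eqref{Xenergy}, $M_n\leq1/\lambda_n$. This gives \eqref{Xfront} for $M_n$ when $j=0$, and for every $j$ when $\lambda_n\leq t$. For $\lambda_n>t$, positivity and \eqref{defF} imply
\[
 M_n\leq\nu_n+\int_{t_0}^t|f_n|\,dt'+2tM_{n-1}^2\lesssim\lambda_n^{-s}+tM_{n-1}^2.
\]
As $t\lambda_n^{-2s}\leq\lambda_n^{-s}$, the bound \eqref{Xfront} for $M_n$ follows by induction on $j$. In particular \eqref{Xtail} holds up to time $t_*$.

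\subsubsection{Positivity}
Suppose that $t_*<\infty$ and $X_n(t_*)=0$, with $n$ active. For $T_n\leq t_1\leq t\leq t_*$, set $G(t_1,t)=\exp\big(2g_n\int_{t_1}^tX_{n+1}\big)$. Dropping the nonnegative source term in \eqref{eqX}, we get
\begin{equation}\label{duhamel}
 G(t_1,t)X_n(t)\geq X_n(t_1)-\int_{t_1}^tG(t_1,t')|f_n(t')|\,dt'.
\end{equation}

Let $T_n'=\max(T_n,\lambda_n^{1/(1+\delta)})$, and assume first that $T_n'>T_n$. For $t\leq\min(T_n',t_*)$ we have $\lambda_n\geq K(t)$. So \eqref{Xtail} gives $G(T_n,t)\leq\exp(CT_n'\lambda_n^{-s})=1+o(1)$. Moreover $\nu_n\sim\lambda_n^{-s}T_n^{-\delta/2}$, whereas $\int_{T_n}^\infty|f_n|\lesssim\lambda_n^{-s}T_n^{-\delta}$. By \eqref{duhamel}, $X_n\geq\nu_n/2$ on this interval. Thus in all cases $t_*>T_n'$. Since $\lambda_n\leq K(T_n')$, we also obtain
\[
 X_n(T_n')\geq\nu_n/2\gtrsim(T_n')^{-2+3\delta/2}.
\]

Let $\eta_1=(\eps_1/8)^{1/2}$. Let $t_1$ be the last time in $[T_n',t_*]$ at which $tX_n(t)\geq\eta_1$, or $t_1=T_n'$ if there is no such time. In both cases
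\begin{equation}\label{start}
 X_n(t_1)\gtrsim t_1^{-2+3\delta/2}.
\end{equation}
On $[t_1,t_*]$, consider $Y_j=tX_{n+1+j}(t)$, $j\geq0$, as functions of $\tau=\log t$. They take values in $[0,b]$. They satisfy the system of Lemma \ref{lemavg} up to the following errors.
\begin{itemize}[leftmargin=5.5mm]
\item Replacing the coefficients $g$ by $1$ costs at most $\eps_1/4$.
\item The source term $g_n(tX_n)^2$ in the equation for $Y_0$ is at most $\eps_1/4$.
\item The forcing contributes at most $t^{-1+\delta}=o(1)$.
\item For the first inactive generation, the missing source term $(tX_{N(t)})^2$ is $O(t^{-2})$ by \eqref{Xenergy}.
\item The jump at activation is $o(1)$.
\end{itemize}
We may thus apply the lemma on consecutive intervals of length $L$ in $\tau$. As $2g_n(1-\eps_1)\leq2-\eps_1$, it gives
\[
 G(t_1,t)\lesssim(t/t_1)^{2-\eps_1},\qquad t_1\leq t\leq t_*.
\]
Recall that $\delta\leq\eps_1/2$. The integral in \eqref{duhamel} is therefore at most
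\[
 C\int_{t_1}^\infty(t/t_1)^{2-\eps_1}\,t^{-3+\delta}\,dt\lesssim t_1^{-2+\delta}.
\]
For $t_0$ large this is smaller than the right-hand side of \eqref{start}. Hence $X_n(t_*)>0$, a contradiction. This completes the proof of Proposition \ref{propX}.\qed

\section{Construction of the solution: proof of Theorems \ref{main} and \ref{main2}}\label{secproof}

We now regard $X$ as a sequence on $\Z^2$, equal to $X_n$ on $\Cc_n$ and to zero outside $\Cc$. There are $O(\log t)$ active generations. So \eqref{Xenergy}, \eqref{Xsup} and \eqref{Xtail} give
\begin{equation}\label{Xsums}
 \|\omega_tX\|_{\ell^1}\lesssim\frac{\log t}t,\qquad
 \sum_{|p|\leq K}\frac{|p|}K\,X_p+\sum_{|p|>K}\omega_t(p)X_p\lesssim\frac{\log t}{t^{1+\delta}}.
\end{equation}

\subsection{The backward problem}

Let $\Qc_t^0$ be obtained from \eqref{defQ} by deleting the triads with both legs in $\Cc_{N(t)}$. Denote its coefficients by $\gamma^0_{p,q}$. They are equal to $\pi_t(p,q)\gamma_{p,q}$ or to zero. Call a frequency active if it belongs to an active generation.

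A mixed triad with two active legs has a hypotenuse of modulus at most $2t^2<t^3$, so its coefficient vanishes. Together with Lemma \ref{thales}, this shows the following for a triad with $\gamma^0_{p,q}\neq0$:
\begin{equation}\label{structure}
 \begin{gathered}
 \text{if both legs are active, or if the hypotenuse is active, then}\\
 p,q\in\Cc_n\text{ and }p+q\in\Cc_{n+1}\text{ for some }n<N(t).
 \end{gathered}
\end{equation}
A point of $\Cc_{n+1}$ is the hypotenuse of two ordered triads. A point $k\in\Cc_n$ is orthogonal to two points of $\Cc_n$, namely $\pm ik$. Hence $\Qc_t^0(X,X)$ is supported on the active frequencies, where it equals $g_{n-1}X_{n-1}^2-2g_nX_nX_{n+1}$. Let $f^\flat$ be the sequence equal to $\Re f$ on the active frequencies and to zero elsewhere. Between activation times, \eqref{eqX} reads
\begin{equation}\label{eqX2}
 \dot X=-iDX+\Qc_t^0(X,X)+f^\flat.
\end{equation}

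We say that $\zeta$ is \emph{admissible} at time $t$ if its active components are purely imaginary. We look for an admissible $\zeta$ such that
\begin{equation}\label{eqzeta}
 \dot\zeta=-iD\zeta+2\Qc_t^0(X,\zeta)+f-f^\flat,\qquad
 \zeta(T_n^-)=\zeta(T_n^+)+\nu_n\mathbf 1_{\Cc_n}\quad\text{if }T_n>t_0.
\end{equation}
The jump condition makes $X+\zeta$ continuous.

\begin{prop}\label{propzeta}
For $t_0$ large and every $f\in\Fc$, problem \eqref{eqzeta} has a unique admissible solution with $\|W_t\zeta(t)\|_{\ell^2}\to0$ as $t\to\infty$. It satisfies
\begin{equation}\label{zetabound}
 \|W_t\zeta(t)\|_{\ell^2}\lesssim t^{-\delta/2},\qquad\text{and in particular}\qquad\|\zeta(t)\|_t\leq t^{-2+2\delta}.
\end{equation}
\end{prop}

\begin{proof}
Polarizing \eqref{defQ}, and using that $X$ is real, we have
\[
 2\Qc_t^0(X,\zeta)=S\zeta-S^*\zeta+P\zeta,
\]
where $S^*$ is the adjoint of $S$ in $\ell^2$ and
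\[
 (S\zeta)_k=\sum_{p+q=k,\ p\perp q}\gamma^0_{p,q}X_p\zeta_q,\qquad
 (P\zeta)_k=-\sum_{q\perp k}\gamma^0_{k,q}\,\overline{\zeta_q}\,X_{k+q}.
\]
By \eqref{structure}, the active components of $S\zeta$, $S^*\zeta$ and $P\zeta$ depend only on the active components of $\zeta$, with real coefficients. Since $D$ vanishes on $\Cc$, the equation preserves admissibility. So do the jumps, when they are crossed backward in time. Again by \eqref{structure}, $P\zeta$ is supported on the active frequencies. For admissible $\zeta$,
\begin{equation}\label{sign}
 (P\zeta)_k=2g_nX_{n+1}\,\zeta_k,\qquad k\in\Cc_n.
\end{equation}
Thus $P$ acts as multiplication by a nonnegative sequence. This is where the positivity of $X$ is used.

The operator $S-S^*$ is skew-adjoint, and
\[
 \Re\big((S-S^*)\zeta,W_t^2\zeta\big)_{\ell^2}
 =\Re\sum_{p\perp q}\gamma^0_{p,q}X_p\,\zeta_q\overline{\zeta_{p+q}}\,\big(W_t(p+q)^2-W_t(q)^2\big).
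\]
For $p\perp q$ we have
\[
 0\leq\frac{W_t(p+q)^2-W_t(q)^2}{W_t(p+q)W_t(q)}\lesssim
 \begin{cases}|p|/K&\text{if }|p|\leq K,\\ \omega_t(p)&\text{if }|p|>K.\end{cases}
\]
By \eqref{Xsums} and the Cauchy--Schwarz inequality, the sum is $O(t^{-1-\delta}\log t)\|W_t\zeta\|_{\ell^2}^2$. The weight $W_t$ increases with $t$, and $D$ is real and diagonal. Therefore $y=\|W_t\zeta\|_{\ell^2}^2$ satisfies
\begin{equation}\label{gronwall}
 \dot y\geq-Ct^{-1-\delta}(\log t)\,y-2\|W_tf\|_{\ell^2}\,y^{1/2}
\end{equation}
between activation times. At such a time the jump is real on $\Cc_n$, where $\zeta(T_n^+)$ is imaginary. Hence $y(T_n^-)=y(T_n^+)+4T_n^{-\delta}$.

The operators in \eqref{eqzeta} are bounded on $H^s$, locally uniformly in time. We may thus solve backward from $\zeta(T)=0$. The coefficient $t^{-1-\delta}\log t$ is integrable, and $\sum_{T_n>t}T_n^{-\delta}\lesssim t^{-\delta}$. So \eqref{defF}, \eqref{gronwall} and Gronwall's lemma give $y(t)\lesssim t^{-\delta}$, uniformly in $T$.

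The difference of two admissible solutions has no jumps and satisfies \eqref{gronwall} without the last term. Its weighted norm at time $t$ is therefore bounded by a constant times its weighted norm at any later time. This gives both convergence as $T\to\infty$ and uniqueness.
\end{proof}

\subsection{The fixed point}

For $f\in\Fc$, let $x=X+\zeta$ be given by Propositions \ref{propX} and \ref{propzeta}. It is locally absolutely continuous with values in $H^s$. By \eqref{eqX2} and \eqref{eqzeta},
\[
 \dot x=-iDx+\Qc_t^0(x,x)-\Qc_t^0(\zeta,\zeta)+f.
\]
Hence $x$ solves \eqref{eqx} as soon as $f=\Psi(f)$, where
\begin{equation}\label{defPsi}
 \Psi(f)=\Qc_t^0(\zeta,\zeta)+(\Qc_t-\Qc_t^0)(x,x)+\Ec_t(x).
\end{equation}

\begin{prop}\label{propfix}
For $t_0$ large, $\Psi$ maps $\Fc$ into itself and has a fixed point.
\end{prop}

\begin{proof}
We estimate the three terms of \eqref{defPsi}, starting with the last one.

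\emph{The remainder.} The weight satisfies
\[
 \omega_t(p+q)\leq\omega_t(p)\omega_t(q),\qquad \omega_t(p+q)\lesssim\omega_t(p)+\omega_t(q),
\]
and $\|h\|_{\ell^1}\lesssim K\|h\|_t$ because $s>1$. By Young's inequality,
\[
 \|X*h\|_t\leq\|\omega_tX\|_{\ell^1}\|h\|_t,\qquad \big\||\zeta|*h\big\|_t\lesssim K\|\zeta\|_t\|h\|_t.
\]
By \eqref{Xsums} and \eqref{zetabound}, convolution with $|x|$ thus has norm $O(t^{-1+3\delta})$ for $\|\cdot\|_t$. Likewise
\begin{equation}\label{xl1}
 \|x\|_{\ell^1}\lesssim t^{-1+3\delta},
\end{equation}
so that $\Ec_t(x)$ is defined. From $|x|^{*j}\leq X^{*j}+j\,|x|^{*(j-1)}*|\zeta|$ we get
\[
 \big\||x|^{*j}\big\|_t\leq\Big(\frac{C\log t}t\Big)^j+j\,(Ct^{-1+3\delta})^{j-1}\,t^{-2+2\delta}.
\]
We insert this in \eqref{majorant} and sum the geometric series:
\begin{equation}\label{est1}
 \|\Ec_t(x)\|_t\lesssim t^{9\sigma}\big(t^{-3}\log^3t+t^{-4+8\delta}\big).
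\end{equation}

\emph{The last active generation.} The term $(\Qc_t-\Qc_t^0)(x,x)$ only involves the generations $N=N(t)$ and $N+1$, and $\lambda_N\sim t^2$. On these generations $|x_k|\lesssim\lambda_N^{-s}$, by \eqref{Xtail} and \eqref{zetabound}. Therefore
\begin{equation}\label{est2}
 \|(\Qc_t-\Qc_t^0)(x,x)\|_t\lesssim(\lambda_N/K)^s\lambda_N^{-2s}\lesssim t^{-4}.
\end{equation}

\emph{The quadratic term in $\zeta$.} Young's inequality is too weak here, and we count triads instead. Those with a given hypotenuse $k$ have their legs on a circle. A circle meets a vertical line in at most two points, so it contains $O(R)$ lattice points with $|p|\leq R$. The Cauchy--Schwarz inequality then gives, for $R\geq1$,
\[
 \sum_{p\perp q,\ |p|\leq R}|u_p\,v_q\,h_{p+q}|\lesssim R^{1/2}\|u\|_{\ell^2}\|v\|_{\ell^2}\|h\|_{\ell^2}.
\]
We estimate $\|\Qc_t^0(\zeta,\zeta)\|_t$ by duality, and sort the triads by the dyadic size $R$ of their shorter leg $p$. Then $\omega_t(p)\leq\omega_t(q)\sim\omega_t(p+q)$. Whichever of the three frequencies is the output, its weight divided by the product of the other two weights is $O(1/\omega_t(p))$. Consequently
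\begin{equation}\label{est3}
 \|\Qc_t^0(\zeta,\zeta)\|_t\lesssim\sum_{R\ \mathrm{dyadic}}\frac{R^{1/2}}{(1+R/K)^s}\,\|\zeta\|_t^2\lesssim K^{1/2}\|\zeta\|_t^2\lesssim t^{-7/2+5\delta}.
\end{equation}

Since $9\sigma<\delta\leq1/100$, each of \eqref{est1}, \eqref{est2} and \eqref{est3} is $o(t^{-3+\delta})$. Thus $\Psi(\Fc)\subset\Fc$ for $t_0$ large.

\emph{Continuity.} The set $\Fc$ is convex, closed and bounded in the separable Hilbert space $L^2([t_0,\infty);\ell^2)$. It is therefore compact and metrizable for the weak topology. Let $f^j\to f$ weakly in $\Fc$, and let $X^j,\zeta^j$ be the corresponding solutions.

On each bounded time interval, \eqref{eqX} is a finite system with uniformly bounded solutions. By the Arzel\`a--Ascoli theorem and uniqueness, $X^j\to X$ locally uniformly. The $\zeta^j$ are bounded in $H^s$ and equicontinuous between activation times. As $H^s$ embeds compactly in $\ell^1$, every subsequence has a further subsequence converging in $\ell^1$, locally uniformly in time. The limit is admissible, solves \eqref{eqzeta} and satisfies \eqref{zetabound}. By uniqueness it is $\zeta$.

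It follows that $\Psi(f^j)(t)\to\Psi(f)(t)$ in $\ell^1$ for each $t$. By dominated convergence, $\Psi(f^j)\to\Psi(f)$ in $L^2([t_0,\infty);\ell^2)$. The Schauder--Tychonoff theorem now provides a fixed point.
\end{proof}

\subsection{Growth of the Sobolev norms}\label{secend}

Let $f$ be a fixed point of $\Psi$. Then $x=X+\zeta$ solves \eqref{eqx} on $[t_0,\infty)$. By Proposition \ref{propNF}, $\xi=x+\Bc_t(x,x)$ solves \eqref{eqxi}. Undoing the changes of variables of Section \ref{secred}, we obtain $w\in C([t_0,\infty);H^s)$ solving \eqref{eqw}. Formula \eqref{defu} then defines a solution $u$ of \eqref{NLS}, with mass $m$.

By \eqref{majorant} and \eqref{xl1}, for $1\leq r\leq s$,
\[
 \|\Bc_t(x,x)\|_{H^r}\lesssim t^{3\sigma}\|x\|_{\ell^1}\|x\|_{H^r}=o(1)\|x\|_{H^r}.
\]
Together with \eqref{zetabound}, this gives
\begin{equation}\label{compare}
 \|w(t)\|_{H^r}\sim\|x(t)\|_{H^r}=\|X(t)\|_{H^r}+O(t^{-\delta/2}),\qquad \|w(t)\|_{L^\infty}\lesssim t^{-1+3\delta}.
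\end{equation}
At the initial time $\lambda_n^s\nu_n\leq t_0^{-\delta/2}$ for each active generation, so $\|X(t_0)\|_{H^s}^2\lesssim t_0^{-\delta}\log t_0$. Hence
\begin{equation}\label{data}
 \|u(t_0)-\sqrt m\|_{H^s}\to0\qquad\text{as }t_0\to\infty.
\end{equation}

We now fix $t_0$, and allow constants to depend on it. Let $1<r\leq s$. We use \eqref{Xsup} for $\lambda_n\leq t$, and \eqref{Xfront} with $j=1$ for the active generations with $\lambda_n>t$. This yields
\[
 \sum_n\lambda_n^{2r}X_n^2\lesssim t^{2r-2}+\log t\lesssim t^{2r-2}.
\]
For the lower bound, \eqref{Xenergy} gives $\sum_n\lambda_n^2X_n^2\geq E_0$, with $E_0>0$ independent of $t$. By \eqref{Xsup}, the generations with $\lambda_n\leq\beta t$ contribute at most $2b^2\beta^2$ to this sum. Choosing $\beta>0$ with $2b^2\beta^2=E_0/2$, we obtain
\[
 \sum_n\lambda_n^{2r}X_n^2\geq(\beta t)^{2r-2}\sum_{\lambda_n>\beta t}\lambda_n^2X_n^2\geq\tfrac12E_0\,(\beta t)^{2r-2}.
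\]
By \eqref{compare}, $\|u(t)\|_{H^r}\sim t^{r-1}$ for large $t$. The norm is continuous and bounded below by $\sqrt m$, so this holds for all $t\geq t_0$. Similarly, \eqref{compare} and \eqref{Xenergy} give \eqref{asympt}.

Since \eqref{NLS} is autonomous, we may translate $t_0$ to $0$. In view of \eqref{data}, this proves Theorem \ref{main2}. For Theorem \ref{main}, we first choose $\delta$ so that the exponent $s$ in \eqref{param} is at least the prescribed one. We then choose $m$ so that $\sqrt m\leq\eps/2$ and $\|V\|_{C^{\sigma/2}}\leq\eps$, and finally we take $t_0$ large.\qed

\begin{thebibliography}{99}

\bibitem{BG} D.~Bambusi and B.~Gr\'ebert, Birkhoff normal form for partial differential equations with tame modulus, \emph{Duke Math. J.} 135 (2006).

\bibitem{BFM} D.~Barbato, F.~Flandoli and F.~Morandin, Energy dissipation and self-similar solutions for an unforced inviscid dyadic model, \emph{Trans. Amer. Math. Soc.} 363 (2011).

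\bibitem{B96} J.~Bourgain, On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE, \emph{Internat. Math. Res. Notices} (1996), no.~6.

\bibitem{B00} J.~Bourgain, Problems in Hamiltonian PDE's, \emph{Geom. Funct. Anal.}, Special Volume, Part I (2000).

\bibitem{CF} R.~Carles and E.~Faou, Energy cascades for NLS on the torus, \emph{Discrete Contin. Dyn. Syst.} 32 (2012).

\bibitem{CW} F.~Catoire and W.-M.~Wang, Bounds on Sobolev norms for the nonlinear Schr\"odinger equation on general tori, arXiv:0809.4633.

\bibitem{Ch} A.~Chabert, A weakly turbulent solution to the cubic nonlinear harmonic oscillator on $\mathbb R^2$ perturbed by a real smooth potential decaying to zero at infinity, \emph{Comm. Partial Differential Equations} 49 (2024).

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010).

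\bibitem{DN} V.~N.~Desnyansky and E.~A.~Novikov, The evolution of turbulence spectra to the similarity regime, \emph{Izv. Akad. Nauk SSSR Fiz. Atmos. Okeana} 10 (1974).

\bibitem{EK} L.~H.~Eliasson and S.~B.~Kuksin, KAM for the nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 172 (2010).

\bibitem{FGL} E.~Faou, L.~Gauckler and C.~Lubich, Sobolev stability of plane wave solutions to the cubic nonlinear Schr\"odinger equation on a torus, \emph{Comm. Partial Differential Equations} 38 (2013).

\bibitem{GG} P.~G\'erard and S.~Grellier, The cubic Szeg\H o equation and Hankel operators, \emph{Ast\'erisque} 389 (2017).

\bibitem{G} M.~Guardia, Growth of Sobolev norms in the cubic nonlinear Schr\"odinger equation with a convolution potential, \emph{Comm. Math. Phys.} 329 (2014).

\bibitem{GK} M.~Guardia and V.~Kaloshin, Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation, \emph{J. Eur. Math. Soc.} 17 (2015).

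\bibitem{H} Z.~Hani, Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 211 (2014).

\bibitem{HPTV} Z.~Hani, B.~Pausader, N.~Tzvetkov and N.~Visciglia, Modified scattering for the cubic Schr\"odinger equation on product spaces and applications, \emph{Forum Math. Pi} 3 (2015).

\bibitem{IP} O.~Ivanovici and F.~Planchon, Dispersion for the Schr\"odinger equation inside strictly convex domains: the general case, arXiv preprint, October 2026.

\bibitem{KP} N.~H.~Katz and N.~Pavlovi\'c, Finite time blow-up for a dyadic model of the Euler equations, \emph{Trans. Amer. Math. Soc.} 357 (2005).

\bibitem{KZ} A.~Kiselev and A.~Zlato\v s, On discrete models of the Euler equation, \emph{Int. Math. Res. Not.} (2005), no.~38.

\bibitem{K} S.~B.~Kuksin, Oscillations in space-periodic nonlinear Schr\"odinger equations, \emph{Geom. Funct. Anal.} 7 (1997).

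\bibitem{PTV} F.~Planchon, N.~Tzvetkov and N.~Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, \emph{Anal. PDE} 10 (2017).

\bibitem{S} G.~Staffilani, On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations, \emph{Duke Math. J.} 86 (1997).

\end{thebibliography}

\end{document}
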